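\documentclass[12pt]{article}

\usepackage{a4}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{indentfirst}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Wermer type sets and currents of finite entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\small\noindent{\bf Abstract.} We prove that a closed positive $(1,1)$-current $T$ in $\C^2$ with locally bounded potential and $T\wedge T=0$ is laminar if its coefficients belong to $L\log L$. We also prove that this condition is optimal. For each $n\ge2$ and each Orlicz class defined by a function of slower growth, we construct such a current in the polydisc of $\C^n$ whose coefficients belong to this class, whose potential is $C^{1,\alpha}$ for all $\alpha<1$, and whose support contains no analytic disc.

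\section{Introduction}
\renewcommand{\thefootnote}{}\footnote{2020 \textit{Mathematics Subject Classification.} Primary 32U40, 32W20; Secondary 32E20, 32Q20.}\footnote{\textit{Key words and phrases.} Analytic structure, Wermer type sets, laminar currents, Monge--Amp\`ere equation.}
This paper is concerned with the analytic structure of currents $T=dd^cu$, where $u$ is a locally bounded plurisubharmonic solution of $(dd^cu)^2=0$ in a domain of $\C^n$, $n\ge2$. The support of $T$ is a pseudoconcave set. If $u$ is of class $C^3$, then the open set where $T\ne0$ is foliated by complex hypersurfaces (Bedford and Kalka [BK]). In general, however, pseudoconcave sets need not have any analytic structure. Developing an idea of Wermer [W], Harz, Shcherbina and Tomassini [HST] constructed in every $\C^n$ a closed pseudoconcave set without analytic varieties of positive dimension, and showed that it is the exact obstruction to the extension of $CR$ functions from the boundary of an unbounded strictly pseudoconvex domain. Their set is pluripolar. We use their term \textit{Wermer type set} for every nonempty closed pseudoconcave set without such varieties, pluripolar or not. Dujardin [D2] proved that in $\C^2$ the support of $T$ can be a Wermer type set even if $u\in C^{1,\alpha}$ for all $\alpha<1$.

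The following example indicates what it costs to destroy the leaves of $T$. We put $dd^c=i\partial\bar\partial$, identify real $(1,1)$-forms with Hermitian matrices, and write $\abs T$ for the trace of $T$ and $\lambda$ for Lebesgue measure.\medskip

\noindent{\bf Example.} On the bidisc $\D^2$ let
\[ u_\varepsilon:=\big(\max\{\re w+\varepsilon\log\abs z,0\}\big)^2,\qquad T_\varepsilon:=dd^cu_\varepsilon. \]
Then $T_\varepsilon\wedge T_\varepsilon=0$. The current $T_0$ is an integral of discs $\{w=\mathrm{const}\}$. For $\varepsilon>0$ none of these discs lies in $\supp T_\varepsilon$, because this set misses the line $\{z=0\}$. The trace $\abs{T_\varepsilon}$ equals $\frac12(1+\varepsilon^2\abs z^{-2})$ where $\abs z>e^{-\re w/\varepsilon}$ and vanishes elsewhere. Integrating in polar coordinates, one finds that $\int\Phi(\abs{T_\varepsilon})\,d\lambda\to\int\Phi(\abs{T_0})\,d\lambda$ as $\varepsilon\to0$ for every continuous function $\Phi(t)=o(t\log t)$. For $\Phi(t)=t\log t$ the limit exceeds $\int\Phi(\abs{T_0})\,d\lambda$ by a positive constant.\bigskip

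Let us recall what is known in $\C^2$. A current is \textit{uniformly laminar} if locally, in suitable coordinates, it is an integral of pairwise disjoint holomorphic graphs over a fixed disc. The current $T$ is \textit{laminar} if for every relatively compact open set $U$ and every $\varepsilon>0$ there is a uniformly laminar current $S\le T$ on an open subset of $U$ whose mass differs from the mass of $T$ in $U$ by less than $\varepsilon$ (see [BLS], [DG]). For $u\in C^2$, a foliation was obtained by Kruzhilin [K] under a symmetry assumption, and recently by Yang and You [YY] in general; they also deduce that $T$ is laminar. For $u\in C^{1,1}$, an example of Sibony (see [D2]) shows that $T$ need not be uniformly laminar. Bedford [B] asked whether in this case a foliation exists on a dense subset of $\supp T$, and the laminarity of Sibony's currents is recorded as unknown in [YY]. The class $C^{1,1}$ has been expected to be the critical one [DG].

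This leads to the question of where exactly analytic structure is lost. We show that this happens well below $C^{1,1}$, at the place suggested by the example. We say that $T$ has \textit{finite entropy} if its coefficients are locally integrable functions and $\abs T\log(2+\abs T)$ is locally integrable.

\begin{theorem} Let $u$ be a locally bounded plurisubharmonic function on an open set $\Omega\subset\C^n$, $n\ge2$. Assume that $T=dd^cu$ satisfies $T\wedge T=0$ and has finite entropy. Then the following assertions hold:
\begin{enumerate}
\item[(1)] If $n=2$, then $T$ is laminar;
\item[(2)] For every $n$, the union of the nonconstant analytic discs which lie in $\supp T$ and on which $u$ is harmonic is dense in $\supp T$. In particular, $\supp T$ is not a Wermer type set.
\end{enumerate}
\end{theorem}

\begin{theorem} Let $n\ge2$, and let $\Phi\colon[0,\infty)\to[0,\infty)$ be a continuous nondecreasing function with $\Phi(0)=0$ and $\Phi(t)=o(t\log t)$ as $t\to\infty$. Then there is a plurisubharmonic function $u$ on the polydisc $\D^n$ such that, with $T=dd^cu$,
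\begin{enumerate}
\item[(1)] $u\in C^{1,\alpha}_{\mathrm{loc}}$ for every $\alpha<1$, $T\ne0$ and $T\wedge T=0$;
\item[(2)] $T$ has integrable coefficients and $\int_{\D^n}\Phi(\abs T)\,d\lambda<\infty$;
\item[(3)] $\supp T$ is contained in $\{\abs{x_n}\le1/2\}$ and contains no analytic variety of positive dimension.
\end{enumerate}
\end{theorem}

Theorem 1 applies to all locally bounded solutions of class $W^{2,p}$, $p>1$. In particular, it answers Bedford's question in $\C^2$, with the foliation understood as a laminar structure of full mass. The Wermer type sets of Theorem 2 have positive Lebesgue measure. Dujardin expected the supports of his currents to have measure zero; hulls of positive measure without analytic structure were constructed by Duval and Levenberg [DL].

To prove Theorem 1 we approximate $kT$, for large $k$, by a K\"ahler metric with Ricci curvature bounded below. Finite entropy implies that its volume is $O(k)$. We then find about $k$ disjoint balls of fixed radius, each of which contains a family of holomorphic graphs of fixed size. The equation defining the metric is of the type used by Berman [Be] to approximate envelopes, and the combination of peak sections with gradient estimates goes back to Tian [T] and Donaldson and Sun [DS]. That entropy should limit ramification is suggested by the work of Bedford and Burns [BBu] and Berman and Berndtsson [BBe], and by de Th\'elin's criterion for laminarity [dT], although we use none of these results. The proof of Theorem 2 alternates subdivision and ramification, as in [D2], and excludes discs by omitting hypersurfaces, as in [S]. The new point there is a ramification which changes the current very little in $L^1$.

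\section{Construction of an auxiliary K\"ahler metric}
In Sections 2--4 we work in $\C^2$ with coordinates $x=(z,w)$. We write $B_r$ for the Euclidean ball of radius $r$ about the origin, $\beta:=dd^c\norm x^2$, and $dA$ for the area measure of $\C$. We fix a bounded plurisubharmonic function $u$ on $B_4$ such that $T=dd^cu$ has integrable coefficients, $T\wedge T=0$, and
\begin{equation}\label{hyp}
\int_{B_4}(2+\abs T)\log(2+\abs T)\,d\lambda\le4\lambda(B_4),\qquad\int_{B_4}\abs{u_{w\bar w}-1}\,d\lambda\le\varepsilon_0.
\end{equation}
Here $\varepsilon_0\le1/20$ is an absolute constant which will be chosen in Lemma \ref{good}. The letters $C$ and $c$ denote positive absolute constants. They never depend on $u$ or on the parameter $k$ below, and those which appear before $\varepsilon_0$ is chosen do not depend on $\varepsilon_0$.

For $k\in\N$ let $u_k$ be a standard regularization of $u$, with radius less than $1/(2k)$ and so small that
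\begin{equation}\label{small}
\int_{B_3}(dd^cu_k)^2\le k^{-2}.
\end{equation}
This is possible by the convergence theorem of Bedford and Taylor [BT]. By Jensen's inequality, $u_k$ satisfies (\ref{hyp}) with the integrals taken over $B_3$.

We regard $B_5$ as a subset of the torus $M:=\C^2/(20\,\Z[i])^2$. Let $\gamma$ be a smooth convex function with $\gamma=0$ on $[0,9]$, $\gamma'>0$ on $(9,\infty)$ and $\gamma'=1$ on $[16,\infty)$. The form $\omega_0$ which equals $dd^c\gamma(\norm x^2)$ on $B_5$ and $\beta$ elsewhere is closed, vanishes on $B_3$ and is positive outside $\overline B_3$. Let $\chi$ be a cutoff function supported in $B_{3.4}$ and equal to $1$ near $\overline B_3$. If $A_k$ is large enough, then $T_k:=A_k\omega_0+dd^c(\chi u_k)$ is semipositive on $M$, and $T_k=dd^cu_k$ on $B_3$. Put $\theta:=kT_k+\beta$. By the theorem of Aubin and Yau [Au], [Y2], there is a smooth function $\phi$ on $M$ such that
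\begin{equation}\label{MA}
g:=\theta+dd^c\phi>0,\qquad\det g=ke^\phi.
\end{equation}
We suppress the dependence of $\theta$, $\phi$ and $g$ on $k$. Let $\Delta:=\tr_gdd^c$ and $dV:=\det g\,d\lambda=ke^\phi d\lambda$.

\begin{lemma}\label{basic} On $M$ one has $\Ric g\ge-g$, $\Delta\phi\le2$ and $\tr_g\beta\le2$.
\end{lemma}
\begin{proof}
By (\ref{MA}), $\Ric g=-dd^c\phi=\theta-g\ge\beta-g$, which gives the first two assertions. Since $\beta$ is flat, the Chern--Lu inequality (see [Y1]) yields
\[ \Delta\log\tr_g\beta\ge\frac{\langle\Ric g,\beta\rangle_g}{\tr_g\beta}\ge\frac{\abs\beta_g^2}{\tr_g\beta}-1\ge\frac12\tr_g\beta-1. \]
We evaluate this at a maximum point of $\tr_g\beta$.
\end{proof}

The next lemma is the only place where finite entropy is needed.

\begin{lemma}\label{volume} One has
\[ \int_{B_2}e^\phi\,d\lambda\le C\qquad\text{and}\qquad\int_{B_2}\phi^+\abs g\,d\lambda\le Ck, \]
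where $\abs g$ is the Euclidean trace of $g$. Moreover, $g/k\to T$ weakly on $B_2$ as $k\to\infty$.
\end{lemma}
\begin{proof}
Let $m$ be a smooth convex function with $m(t)=1/2$ for $t\le0$ and $m(t)=t$ for $t\ge1$. Put $F:=m(\phi)$ and $\tilde g:=\theta+dd^cF$. Then $\tilde g\ge m'(\phi)g+(1-m'(\phi))\theta\ge0$, and $\tilde g=g$ on $\{\phi>1\}$. Let
\[ \eta:=(9-\norm x^2)^+,\quad\sigma:=2+\abs{T_k},\quad E:=\int\eta^6e^Fd\lambda,\quad I:=\int\eta^4F\,\tilde g\wedge\beta. \]
We have $dd^c\eta^6\le C\eta^4\beta$ and $dd^c\eta^4\le C\eta^2\beta$. By (\ref{hyp}) and (\ref{small}), $\int\eta^6\theta^2\le Ck$. Hence integration by parts gives
\[ \int\eta^6\tilde g^2=\int\eta^6\theta^2+\int F\,dd^c\eta^6\wedge(\tilde g+\theta)\le Ck+CI+Ck\int\eta^4F\sigma\,d\lambda. \]
Since $F\,dd^cF\le\frac12dd^cF^2$, a second integration by parts gives
\begin{equation}\label{I}
I\le\int\eta^4F\,\theta\wedge\beta+\frac12\int F^2dd^c\eta^4\wedge\beta\le Ck\int\eta^4F\sigma\,d\lambda+C\int\eta^2F^2d\lambda.
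\end{equation}
By (\ref{MA}), $kE\le Ck+C\int\eta^6\tilde g^2$. Therefore
\begin{equation}\label{E}
E\le C+C\int(\eta^4F\sigma+\eta^2F^2)\,d\lambda.
\end{equation}
For every $\delta\in(0,1)$, Young's inequality gives
\[ \eta^4F\sigma\le\delta\eta^6e^F+\eta^4\sigma\log\frac\sigma{\delta\eta^2},\qquad\eta^2F^2\le C(\eta^6e^F)^{1/3}\le\delta\eta^6e^F+C_\delta. \]
In view of (\ref{hyp}), the integral in (\ref{E}) is thus at most $2\delta E+C_\delta$. Taking $\delta$ small, we get $E\le C$, and then $I\le Ck$ by (\ref{I}). This proves both estimates, because on $\{\phi\le1\}$ one has $\abs g=\det g\cdot\tr_g\beta\le2ek$.

Finally, Lemma \ref{basic} implies $\det g\ge1/4$, so $\abs\phi\le\log(4k)+e^\phi$. Thus $\phi/k\to0$ in $L^1(B_2)$, and $g/k=dd^cu_k+(\beta+dd^c\phi)/k\to T$.
\end{proof}

\section{Existence of holomorphic graphs -- Part I}
In this section we show that there are many points near which $g$ does not collapse. Let $B_g(x,r)$ be the geodesic ball and $V(x,r)$ its volume. Since $\Ric g\ge-g$, the following standard facts hold for $0<r\le1$, with constants depending only on $r$. None of them requires a lower bound for the volume.
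\begin{enumerate}
\item[(A)] (Volume and Laplacian comparison, see [L].) One has $V(x,2r)\le CV(x,r)$ and $V(x,r)\le C$. There is a Lipschitz function $0\le\chi\le1$, supported in $B_g(x,r)$ and equal to $1$ on $B_g(x,r/2)$, with $\abs{d\chi}_g\le C$ and $\Delta\chi\ge-C$ in the sense of distributions.
\item[(B)] (Mean value inequality, see [LS], [L].) If $v\ge0$ is locally Lipschitz and $\Delta v\ge-5v$ weakly on $B_g(x,r)$, then
\[ \sup_{B_g(x,r/2)}v\le\frac C{V(x,r)}\int_{B_g(x,r)}v\,dV. \]
\item[(C)] (Weak Harnack inequality.) If $v>0$ is smooth and $\Delta v\le2v$ on $B_g(x,2r)$, then
\[ \frac1{V(x,r)}\int_{B_g(x,r)}v^{3/2}\,dV\le C\inf_{B_g(x,r)}v^{3/2}. \]
This is Moser's inequality, based on the Sobolev and Poincar\'e inequalities of [SC]. In real dimension $4$ it holds for all exponents less than $2$.
\item[(D)] (Gradient estimate [CY].) If $v$ is harmonic on $B_g(x,r)$, then $\abs{dv}_g\le C\sup\abs v$ on $B_g(x,r/2)$.
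\end{enumerate}
We use these facts only for radii which are absolute constants. Put $a_0:=1/10$. Since $\beta\le2g$, we have $B_g(x,2a_0)\subset B_1$ for $x\in B_{1/2}$. Put also
\[ J:=\abs{dz}_g^2=\frac{g_{w\bar w}}{\det g}\le2. \]

\begin{lemma}\label{slice} Let $x=(z_0,w_0)\in B_{1/2}$ and $J(x)\ge1/\Lambda$. Then
\[ \int_{\{z=z_0\}\cap B_g(x,a_0/2)}g_{w\bar w}\,dA(w)\le C_\Lambda V(x,a_0), \]
where $C_\Lambda$ depends only on $\Lambda$.
\end{lemma}
\begin{proof}
For $0<\varepsilon<1$ the function $v:=\log5-\log(\abs{z-z_0}^2+\varepsilon)$ is positive and plurisuperharmonic on $B_1$. By (D), applied to $z-z_0$, the ball $B_g(x,a_0)$ contains a point where $\abs{z-z_0}\ge c\Lambda^{-1/2}$. Hence (C) gives $\int_{B_g(x,a_0)}v\,dV\le C_\Lambda V(x,a_0)$. With $\chi$ as in (A) for $r=a_0$, we obtain
\[ \int\chi\,g_{w\bar w}\,\frac\varepsilon{(\abs{z-z_0}^2+\varepsilon)^2}\,d\lambda=-\int\chi\,\Delta v\,dV\le C\int_{B_g(x,a_0)}v\,dV\le C_\Lambda V(x,a_0). \]
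Now let $\varepsilon\to0$.
\end{proof}

Let $\rho_k:=(u_k)_{w\bar w}$. Given constants $\Lambda$ and $v_0$, we call a point $x=(z_0,w_0)\in B_{1/2}$ \textit{good} if
\begin{enumerate}
\item[(G1)] $\phi(x)\le\Lambda$ and $J(x)\ge1/\Lambda$;
\item[(G2)] $\int_{B_g(x,a_0)}\phi^-\,dV\le\Lambda V(x,a_0)$;
\item[(G3)] the mean value of $\abs{\rho_k(z_0,\cdot)-1}$ over the disc $\{\abs{w-w_0}<2k^{-1/2}\}$ is at most $1/4$;
\item[(G4)] $V(x,a_0)\ge v_0$.
\end{enumerate}

\begin{lemma}\label{good} The absolute constants $\Lambda$, $\varepsilon_0$, $v_0$ can be chosen so that for all large $k$ there are at least $ck$ good points $x_i$ for which the balls $B_g(x_i,a_0)$ are pairwise disjoint.
\end{lemma}
\begin{proof}
Consider on $B_{1/2}$ the measure
\[ \mu:=k^{-1}g_{w\bar w}\,d\lambda=Je^\phi\,d\lambda=k^{-1}J\,dV. \]
Since $\lambda(B_{1/2})=\pi^2/32>3/10$, Lemma \ref{volume} and (\ref{hyp}) show that $\mu(B_{1/2})\ge1/4$ for large $k$. We remove four sets of $\mu$-measure at most $1/20$.\smallskip

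\noindent\textsc{Step 1}: \textit{Conditions (G1) and (G2).} By Lemma \ref{volume}, the sets $\{\phi>\Lambda\}$ and $\{J<1/\Lambda\}$ have $\mu$-measure at most $C/\Lambda$. Further, by Fubini's theorem and (A),
\[ \int_M\Big(\frac1{V(x,a_0)}\int_{B_g(x,a_0)}\phi^-dV\Big)dV(x)\le C\int_M\phi^-dV=Ck\int_M\phi^-e^\phi d\lambda\le Ck. \]
As $\mu\le2k^{-1}dV$, condition (G2) also fails only on a set of $\mu$-measure at most $C/\Lambda$. We fix $\Lambda$ so that (G1) and (G2) hold outside a set of $\mu$-measure at most $1/20$. On the remaining set, $\mu\le2e^\Lambda\lambda$.\smallskip

\noindent\textsc{Step 2}: \textit{Condition (G3).} By (\ref{hyp}) and Fubini's theorem, (G3) fails on a set of Lebesgue measure at most $4\varepsilon_0$. We fix $\varepsilon_0$ with $8e^\Lambda\varepsilon_0\le1/20$.\smallskip

\noindent\textsc{Step 3}: \textit{Condition (G4).} Let $\mathcal M$ be the Hardy--Littlewood maximal function, in the variable $w$, of $(g_{w\bar w}/k)^{1/2}$ restricted to $B_2$. Then $\int\mathcal M^2d\lambda\le C\int_{B_2}e^\phi d\lambda\le C$. We fix $\Lambda'$ with $2e^\Lambda\lambda(\{\mathcal M>\Lambda'\})\le1/20$ and remove $\{\mathcal M>\Lambda'\}$.

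A Lipschitz function $f$ in the plane satisfies $\abs{f(w)-f(w')}\le C\abs{w-w'}(M_f(w)+M_f(w'))$, where $M_f$ is the maximal function of $\abs{\nabla f}$ over radii at most $2\abs{w-w'}$ (see [H]). We apply this to the $g$-distance from a point. It follows that there is an absolute constant $c'$ such that two remaining points $(z,w)$, $(z,w')$ are at $g$-distance less than $a_0/2$ whenever $\abs{w-w'}\le2c'k^{-1/2}$.

Let $Z$ be the set of remaining points with $V(x,a_0)<v_0$. Cover $\{\abs w<1/2\}$ by at most $Ck$ squares $Q$ of side $c'k^{-1/2}$. If $Z\cap(\{z\}\times Q)$ contains a point $x$, then it lies in $B_g(x,a_0/2)$. By Lemma \ref{slice}, the integral of $g_{w\bar w}\,dA(w)$ over this set is then at most $Cv_0$. Summing over $Q$ and integrating in $z$, we get $\mu(Z)\le Cv_0$. We fix $v_0$ so that this is at most $1/20$.\smallskip

Thus the set of good points has $\mu$-measure at least $1/20$, and hence $g$-volume at least $k/40$. Take a maximal family of good points with mutual distances at least $2a_0$. The balls $B_g(x_i,2a_0)$ cover the set of good points and have volume at most $C$. So the family has at least $ck$ members.
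\end{proof}

\section{Existence of holomorphic graphs -- Part II}
We now construct near each good point a holomorphic function whose level curves contain graphs of fixed size. We use the Ohsawa--Takegoshi theorem in the following form [O]. Let $G\subset\C^n$, $n\le2$, be a pseudoconvex domain and $\varphi$ a plurisubharmonic function on $G$. Then every holomorphic function $f$ on $G_0:=G\cap\{x_1=0\}$ has a holomorphic extension $F$ to $G$ with
\begin{equation}\label{OT}
\int_G\frac{\abs F^2e^{-\varphi}}{(1+\abs{x_1}^2)^2}\le C\int_{G_0}\abs f^2e^{-\varphi}.
\end{equation}
For $n=1$ the last integral means the value at the origin.

\begin{lemma}\label{zeta} There is an absolute constant $a\in(0,a_0/4)$ such that for every good point $x$ there exists a holomorphic function $\zeta$ on $B_g(x,a)$ with the following properties:
\begin{enumerate}
\item[(1)] $\abs\zeta+\abs{d\zeta}_g\le C$, and $\abs{d\zeta(x)}_g\ge c$;
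\item[(2)] $\abs{dz\wedge d\zeta}_g^2\ge ce^{-\phi}$.
\end{enumerate}
Moreover,
\begin{equation}\label{phi}
\int_{B_g(x,a_0/4)}(1+\abs\phi)^{3/2}\,dV\le C.
\end{equation}
\end{lemma}
\begin{proof}
\noindent\textsc{Step 1}: \textit{Proof of (\ref{phi}).} By Lemma \ref{basic}, $\Delta(1+\phi^-)\ge-2$. Hence (B) and (G2) give $\phi\ge-C_1$ on $B_g(x,a_0/2)$ with an absolute constant $C_1$. We apply (C) to $\phi+C_1+1$ and use $\phi(x)\le\Lambda$.\smallskip

\noindent\textsc{Step 2}: \textit{Two holomorphic functions on $B_2$.} Let $x=(z_0,w_0)$. On the slice $B_2\cap\{z=z_0\}$ we use the coordinate $\xi:=\sqrt k\,(w-w_0)$. The restriction $\varphi$ of $ku_k$ to the slice satisfies $\varphi_{\xi\bar\xi}=\rho_k$. Let
\[ v(\xi):=\frac1\pi\int_{\abs t<2}\log\abs{\xi-t}^2\,\min\{\varphi_{\xi\bar\xi}(t),1\}\,dA(t). \]
Then $\varphi-v$ is subharmonic and $v(0)\le C$. By (G3) the density in this integral has total mass at least $3\pi$, so $v\ge3\log(1+\abs\xi^2)-C$. Applying (\ref{OT}) with the weight $\varphi-v$, we find a holomorphic function $e_0$ on the slice with
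\[ e_0(0)=e^{\varphi(0)/2},\qquad\int(1+\abs\xi^2)\abs{e_0}^2e^{-\varphi}\,dA(\xi)\le C. \]
Note that $dA(\xi)=k\,dA(w)$. Applying (\ref{OT}) again, we extend $e_0$ and $\xi e_0$ to holomorphic functions $f_0$ and $f_1$ on $B_2$ with $k\int_{B_2}\abs{f_j}^2e^{-ku_k}d\lambda\le C$.

The function $\psi:=ku_k+\norm\cdot^2+\phi$ is a potential of $g$ on $B_2$, and $e^{-\psi}dV\le ke^{-ku_k}d\lambda$. We view $f_0,f_1$ as sections of the trivial line bundle with the metric $\norm f_\psi^2:=\abs f^2e^{-\psi}$. Then, using (G1),
\begin{equation}\label{peak}
\int_{B_2}\norm{f_j}_\psi^2\,dV\le C,\qquad\norm{f_0(x)}_\psi^2=e^{-\phi(x)-\norm x^2}\ge c.
\end{equation}

\noindent\textsc{Step 3}: \textit{The function $\zeta$.} The curvature of this line bundle is $g$. For a holomorphic section $f$ and the Chern connection $\nabla$, the Bochner formulas read
\begin{align*}
\Delta\norm f_\psi^2&=\norm{\nabla f}_\psi^2-2\norm f_\psi^2,\\
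\Delta\norm{\nabla f}_\psi^2&=\norm{\nabla\nabla f}_\psi^2+2\norm f_\psi^2-4\norm{\nabla f}_\psi^2+\Ric(\nabla f,\nabla f)\ge-5\norm{\nabla f}_\psi^2.
\end{align*}
We multiply the first formula by $\chi^2$, with $\chi$ from (A), and integrate by parts. With (\ref{peak}) this gives $\int_{B_g(x,a_0/2)}\norm{\nabla f_j}_\psi^2\,dV\le C$. Now (B), (A) and (G4) yield
\[ \norm{f_j}_\psi+\norm{\nabla f_j}_\psi\le C\quad\text{on }B_g(x,a_0/4). \]
Hence $\norm{f_0}_\psi\ge c$ on $B_g(x,a_1)$ for some absolute constant $a_1\le a_0/4$. On this ball $\zeta:=f_1/f_0$ is holomorphic and satisfies $\abs\zeta+\abs{d\zeta}_g\le C$.\smallskip

\noindent\textsc{Step 4}: \textit{The Jacobian.} The holomorphic function $W:=k^{-1/2}\,\partial\zeta/\partial w$ satisfies $W(x)=1$, since $\zeta=\xi$ on the slice. By (\ref{MA}),
\[ \abs W^2e^{-\phi}=\abs{dz\wedge d\zeta}_g^2\le2\abs{d\zeta}_g^2\le C. \]
At $x$ this gives $\abs{d\zeta(x)}_g\ge c$. It also shows that the subharmonic function $\log^+\abs W$ is at most $C+\abs\phi$. By (\ref{phi}), (B), (A) and (G4), $W$ is bounded by $C$ on $B_g(x,a_1/2)$. Then (D) implies $\abs W\ge1/2$ on $B_g(x,a)$ for a suitable absolute constant $a$. This proves (2).
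\end{proof}

Since $\phi$ need not be bounded above, the map $(z,\zeta)$ is not uniformly bi-Lipschitz. The estimate (\ref{phi}) will replace this property. It matters here that the exponent $3/2$ is greater than $1$.

\begin{lemma}\label{graphs} There is an absolute constant $b>0$ with the following property. For every good point $x$ there is a measurable set of values $t\in\C$, of area at least $c$, for which the curve $\{\zeta=t\}\subset B_g(x,a)$ contains a holomorphic graph $w=h(z)$ over a disc of radius $2b$.
\end{lemma}
\begin{proof}
\noindent\textsc{Step 1}: \textit{The open set $U:=\zeta(B_g(x,a/2))$ has area $A(U)\ge c$.} We use an argument of Alexander [Al]. The Cauchy transform $F(t):=\frac1\pi\int_U(t-t')^{-1}dA(t')$ satisfies $\abs F\le CA(U)^{1/2}$, and $F(t)-\bar t$ is holomorphic on $U$. Thus $F\circ\zeta$ is harmonic on $B_g(x,a/2)$, and $\bar\partial(F\circ\zeta)=d\bar\zeta$. By (D), $\abs{d\zeta(x)}_g\le CA(U)^{1/2}$.\smallskip

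\noindent\textsc{Step 2}: \textit{Choice of the curves.} Let $I(t)$ be the integral of $(1+\abs\phi)^{3/2}$ over $\{\zeta=t\}$ with respect to the $g$-area. By the coarea formula and (\ref{phi}),
\[ \int_\C I(t)\,dA(t)\le C\int_{B_g(x,a)}(1+\abs\phi)^{3/2}\abs{d\zeta}_g^2\,dV\le C. \]
Hence $I(t)\le C$ for all $t$ in a subset of $U$ of area at least $c$. Fix such a $t$ and a point $y=(z_1,w_1)\in B_g(x,a/2)$ with $\zeta(y)=t$.\smallskip

\noindent\textsc{Step 3}: \textit{Continuation of the graph through $y$.} By Lemma \ref{zeta}, $\partial\zeta/\partial w$ has no zeros, so near $y$ the curve is a graph $w=h(z)$. Suppose that $h$ extends to the disc $D:=\{\abs{z-z_1}<s\}$, $s\le1/8$, with graph in $B_g(x,a)$. The metric induced on the graph is $\ell(z)\abs{dz}^2$, where
\[ \ell=\frac{\abs{d\zeta}_g^2}{\abs{dz\wedge d\zeta}_g^2}\le Ce^\phi. \]
Consequently,
\begin{equation}\label{ell}
\int_D\ell\,\log^{3/2}(e+\ell)\,dA\le CI(t)\le C.
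\end{equation}
Let $f(z)$ be the $g$-distance from $y$ to $(z,h(z))$, and let $f_D$ be the mean value of $f$ over $D$. Then $\abs{\nabla f}^2\le\ell$, and by [GT, Lemma 7.16]
\[ \abs{f(z)-f_D}\le C\int_D\frac{\ell(z')^{1/2}}{\abs{z-z'}}\,dA(z')\qquad\text{for }z\in D. \]
The set where $\ell(z')\le\abs{z-z'}^{-1}$ contributes at most $Cs^{1/2}$. On the rest of $D$ one has $\log(e+\ell(z'))\ge\log(1/\abs{z-z'})$. By (\ref{ell}) and the Cauchy--Schwarz inequality, this part contributes at most
\[ C\Big(\int_{\abs\tau<2s}\frac{dA(\tau)}{\abs\tau^2\log^{3/2}(1/\abs\tau)}\Big)^{1/2}\le C\Big(\log\frac1{2s}\Big)^{-1/4}. \]
As $f(z_1)=0$, there is an absolute constant $b\le1/16$ such that $f\le a/4$ on $D$ whenever $s\le2b$.

In this case the graph lies in the closure of $B_g(x,3a/4)$, a compact set on which $\partial\zeta/\partial w\ne0$. Hence $h'$ is bounded on $D$. By the implicit function theorem, $h$ extends to a larger disc, with graph still in $B_g(x,a)$. The maximal radius is therefore greater than $2b$.
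\end{proof}

We denote by $\Gamma_h$ the graph of $h$ and by $[\Gamma_h]$ the current of integration over it.

\begin{lemma}\label{piece} There are a disc $D\subset\D$ of radius $b$ and a positive measure $\nu$ of mass $c$ on the compact space of holomorphic functions $h\colon D\to\overline\D$ such that
\[ T\ge\int[\Gamma_h]\,d\nu(h)\qquad\text{on }D\times\tfrac54\D. \]
\end{lemma}
\begin{proof}
Fix discs $D_1,\dots,D_N$ of radius $b$, with $N\le C$, such that every disc of radius $2b$ contained in $\D$ contains one of the closures $\overline D_l$. Let $x_i$ be the points from Lemma \ref{good} and $\zeta_i$ the corresponding functions. Let $U_{i,l}$ be the set of all $t$ such that $\{\zeta_i=t\}$ contains a holomorphic graph over a neighbourhood of $\overline D_l$. By the implicit function theorem, $U_{i,l}$ is open and such a graph can be chosen locally continuously in $t$. So there is a Borel choice $t\mapsto h_{i,t}$ on $U_{i,l}$. All these graphs lie in $B_1$.

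By Lemmas \ref{good} and \ref{graphs}, there is an index $l$ with $\sum_iA(U_{i,l})\ge ck$. Passing to a subsequence, we may assume that $D:=D_l$ does not depend on $k$. On $B_g(x_i,a)$ we have
\[ Cg\ge i\,d\zeta_i\wedge d\bar\zeta_i=2\int_\C[\zeta_i=t]\,dA(t), \]
and these balls are pairwise disjoint. Hence, on $D\times\frac54\D\subset B_2$,
\[ \frac gk\ge\frac ck\sum_i\int_{U_{i,l}}[\Gamma_{h_{i,t}}]\,dA(t)\ge\int[\Gamma_h]\,d\nu_k(h), \]
where the mass of $\nu_k$ is a positive absolute constant. Let $\nu$ be a weak limit of the $\nu_k$. The map $h\mapsto[\Gamma_h]$ is continuous, and $g/k\to T$ by Lemma \ref{volume}. This proves the lemma.
\end{proof}

\section{Construction of a Wermer type set of positive measure}
In this section $n\ge2$ is arbitrary, $K:=\overline\D^n$, and $\Phi$ is as in Theorem 2. If $S$ is a polynomial of degree at most $d$ and $F\ge0$ is a Borel function on $\C$, then
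\begin{equation}\label{coarea}
\int_KF(S)\abs{dS}^2\,d\lambda\le n\pi^{n-1}d\int_\C F\,dA.
\end{equation}
Indeed, on each line parallel to a coordinate axis, $S$ is constant or takes each value at most $d$ times.

For a continuous function $\varrho\ge0$ with compact support in $\C$, let
\[ U_\varrho(t):=\frac1\pi\int\log\abs{t-t'}^2\varrho(t')\,dA(t'). \]
We call a function \textit{elementary} if it is given as a finite sum $u=\mathrm{const}+\sum_jU_{\varrho_j}\circ P_j$, where the $P_j$ are nonconstant polynomials and the compact sets $K\cap P_j^{-1}(\supp\varrho_j)$ are pairwise disjoint. The union of these sets is denoted by $X(u)$. The form
\[ dd^cu=\sum_j\varrho_j(P_j)\,i\,dP_j\wedge d\overline P_j \]
is continuous, vanishes on $K\setminus X(u)$, and has rank at most one on $K$. Thus $(dd^cu)^2=0$ on $\D^n$.

\begin{lemma}\label{step} Let $u$ be elementary and let $\ell$ be a complex affine function with $\abs\ell\le1/2$ on $K$. Let $r,\varepsilon>0$ and $0<\alpha<1$. Then there is an elementary function $\tilde u$ such that
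\begin{enumerate}
\item[(1)] $X(\tilde u)\subset X(u)$;
\item[(2)] $\norm{\tilde u-u}_{C^{1,\alpha}(\alpha K)}<\varepsilon$ and $\norm{dd^c\tilde u-dd^cu}_{L^1(K)}<\varepsilon$;
\item[(3)] $\int_K\Phi(\abs{dd^c\tilde u})\,d\lambda<\int_K\Phi(\abs{dd^cu})\,d\lambda+\varepsilon$;
\item[(4)] there is no analytic disc $\gamma\colon\overline\D\to X(\tilde u)$ with $\ell(\gamma(0))=0$ and $\abs{\ell\circ\gamma}\ge r$ on $\partial\D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Because of (1), the summands of $u$ can be treated separately. So let $u=U_\varrho\circ P$. We use twice the following consequence of interior elliptic estimates:
\begin{enumerate}
\item[$(\ast)$] Functions which tend to zero uniformly on $K$ and have uniformly bounded Laplacians there tend to zero in $C^{1,\alpha}(\alpha K)$.
\end{enumerate}
Four parameters $\delta$, $m$, $L$, $s$ will be chosen, in this order.\smallskip

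\noindent\textsc{Step 1}: \textit{Subdivision.} For $0<\delta<1/4$ let $\kappa\colon[0,\infty)\to[0,1]$ be continuous, supported in $[\delta,1-\delta]$, and equal to $1$ on $[2\delta,1-2\delta]$. Let $0<s\le1$. By Vitali's covering theorem there are finitely many disjoint closed discs in $\{\varrho>0\}$, with centres $c_j$ and radii $s_j\le s$, which cover $\{\varrho>0\}$ up to area $\delta$ and on each of which $\varrho$ oscillates by less than $\delta$. Let $t_j$ be the minimum of $\varrho$ on the $j$-th disc, and put
\[ \varrho'(t):=\sum_jt_j\,\kappa\big(\abs{t-c_j}/s_j\big),\qquad u':=U_{\varrho'}\circ P,\qquad T':=dd^cu'. \]
Then $0\le\varrho'\le\varrho$, and $\norm{\varrho-\varrho'}_{L^1}=O(\delta)$ uniformly in $s$. In particular, $u'\to u$ uniformly on $K$ as $\delta\to0$. By (\ref{coarea}) and $(\ast)$, we can fix $\delta$ so that $u'$ satisfies (2) with $\varepsilon/2$ in place of $\varepsilon$, for every $s$.\smallskip

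\noindent\textsc{Step 2}: \textit{Ramification.} Fix $m\ge2$ with $(1-\delta/2)^m\le r/2$. For large $L\in\N$ put $N:=L+m$ and
\[ p_j:=\frac{P-c_j}{s_j},\qquad S_j:=p_j^m-\ell,\qquad Q_j:=p_j^LS_j,\qquad q_j:=\abs{Q_j}^{1/N}. \]
From now on, constants $C$ may depend on $P,\varrho,\ell,\delta,m$, but not on $L$, $s$ or $j$. Note that $\sum s_j^2\le C$ and $\deg S_j\le C$.

Write the potential $U_{\kappa(\abs\cdot)}(t)$ as $v(\abs t)$. The function $v$ is constant on $[0,\delta]$ and is a constant multiple of the logarithm on $[1-\delta,\infty)$. We have $u'=C_0+\sum t_js_j^2\,v(\abs{p_j})$ with some constant $C_0$, and we define
\[ \tilde u:=C_0+\sum_jt_js_j^2\,v(q_j),\qquad\tilde T:=dd^c\tilde u. \]
The function $t\mapsto v(\abs t^{1/N})$ is the potential of a continuous density supported in $\{\delta^N\le\abs t\le(1-\delta)^N\}$. Let
\[ X_j:=K\cap\{\delta\le q_j\le1-\delta\},\qquad Y_j:=K\cap\{\abs{p_j}<1\}. \]
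On $K\setminus Y_j$ we have $\abs{Q_j}\ge1/2$, and hence $q_j>1-\delta$ for large $L$. Thus $X_j\subset Y_j$. The sets $Y_j$ are pairwise disjoint and lie in $X(u)$. So $\tilde u$ is elementary and satisfies (1). Since $\abs{S_j}\le2$ on $Y_j$, for large $L$ we also have
\begin{equation}\label{lower}
\abs{p_j}\ge\delta/2\quad\text{and}\quad\abs{S_j}\ge\delta^N\quad\text{on }X_j.
\end{equation}

\noindent\textsc{Step 3}: \textit{Proof of (4).} Suppose that such a disc $\gamma$ exists. It lies in one of the sets $X_j$, so $p:=p_j\circ\gamma$ and $S:=S_j\circ\gamma$ have no zeros. At a point of $\partial\D$ where $\abs p\le1-\delta/2$ we have $\abs{p^m}\le r/2$, and therefore $\abs S\ge r/2$. At a point where $\abs p\ge1-\delta/2$ we have
\[ \abs S\le\Big(\frac{1-\delta}{1-\delta/2}\Big)^L<\frac r2 \]
if $L$ is large. Hence $\abs p\ne1-\delta/2$ on $\partial\D$, and one of the two cases occurs on the whole circle. By Rouch\'e's theorem, $\ell\circ\gamma=p^m-S$ has as many zeros in $\D$ as $S$ in the first case, and as $p^m$ in the second. This contradicts $\ell(\gamma(0))=0$.\smallskip

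\noindent\textsc{Step 4}: \textit{The entropy of $\tilde T$ is bounded.} On $X_j$ one has
\begin{equation}\label{newT}
\tilde T=t_j\,\kappa(q_j)\,q_j^2\;i\,\omega_j\wedge\overline\omega_j,\qquad\omega_j:=\frac LN\,\frac{dP}{p_j}+\frac{s_j}N\,\frac{dS_j}{S_j}.
\end{equation}
By (\ref{lower}) it follows that $\abs{\tilde T}\le C\abs{dP}^2+CH$ on $K$, where
\[ H:=\frac{s_j^2\abs{dS_j}^2}{N^2\abs{S_j}^2}\ \text{ on }X_j,\qquad H:=0\ \text{ outside }\textstyle\bigcup X_j. \]
We have $s_j\abs{dS_j}\le C$ on $Y_j$. Hence (\ref{lower}) and (\ref{coarea}) give
\begin{equation}\label{H}
H\le C\delta^{-2N},\qquad\int_KH\,d\lambda\le\frac C{N^2}\sum_js_j^2\int_{\delta^N\le\abs t\le2}\frac{dA(t)}{\abs t^2}\le\frac CN.
\end{equation}
Therefore $\int_KH\log(2+H)\,d\lambda\le C$, and so
\begin{equation}\label{entropy}
\int_K\abs{\tilde T}\log(2+\abs{\tilde T})\,d\lambda\le C.
\end{equation}

\noindent\textsc{Step 5}: \textit{$\norm{\tilde T-T'}_{L^1(K)}\to0$ as $L\to\infty$ and $s\to0$.} Both forms vanish on $K$ outside the sets $Y_j':=Y_j\cap\{\abs{p_j}\ge\delta/2\}$. Fix $\tau>0$. On $Y_j'\cap\{\abs{S_j}\ge\tau\}$ we have $q_j/\abs{p_j}\to1$ and $\omega_j-dP/p_j\to0$ as $L\to\infty$, uniformly in $j$ and $s$. By (\ref{newT}), $\tilde T-T'\to0$ uniformly on these sets.

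On $W_j:=Y_j'\cap\{\abs{S_j}<\tau\}$ we use the identity $mp_j^{m-1}dP=s_j(dS_j+d\ell)$, which gives $\abs{dP}^2\le Cs_j^2(\abs{dS_j}^2+1)$. By (\ref{coarea}) and (\ref{H}),
\[ \sum_j\int_{W_j}\big(\abs{\tilde T}+\abs{T'}\big)\,d\lambda\le C\big(\tau^2+s^2+N^{-1}\big). \]
As $\tau$ is arbitrary, the claim follows.\smallskip

\noindent\textsc{Step 6}: \textit{Proof of (2) and (3).} By (\ref{entropy}) and the assumption on $\Phi$, the integral of $\Phi(\abs{\tilde T})$ over $K\cap\{\abs{\tilde T}>R\}$ tends to zero as $R\to\infty$, uniformly in $L$ and $s$. The function $\Phi(\min\{\cdot,R\})$ is bounded and uniformly continuous, and $\abs{T'}\le\abs{dd^cu}$. By Step 5 we can thus fix $L$ so that (3) and the $L^1$ estimate in (2) hold for all sufficiently small $s$.

With $L$ fixed, (\ref{H}) shows that $\tilde T$ is bounded on $K$ uniformly in $s$. On $Y_j$ we have $\abs{v(q_j)-v(\abs{p_j})}\le C$. On $K\setminus Y_j$ this difference is at most $C\big\lvert\log\abs{1-\ell p_j^{-m}}\big\rvert\le C/\abs{p_j}$. Hence on $K$
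\[ \abs{\tilde u-u'}\le C\sum_js_j^2\min\Big\{1,\frac{s_j}{\abs{P-c_j}}\Big\}\le C\sqrt s. \]
Here we used that the discs with $\abs{P-c_j}\le\sqrt s$ have total area at most $4\pi s$, while for the others the minimum is at most $\sqrt s$. By $(\ast)$, the remaining estimate in (2) holds for small $s$.
\end{proof}

\section{Proofs of the theorems. Open questions}
\noindent{\bf Proof of Theorem 1.} Let first $n=2$. Call a closed positive $(1,1)$-current \textit{admissible} if it has locally bounded potentials, zero self-intersection and finite entropy. Let $R$ be admissible and let $0\le S\le R$ be closed. The local potentials of $S$ and $R-S$ are bounded above and their sum is bounded, so both are bounded. If $S'$ is another such current, then $0\le S\wedge S'\le R\wedge R=0$. In particular, $S$ is admissible.

By a \textit{piece} we mean a current $\int[\Gamma_h]\,d\nu(h)$ on a bidisc $Z$ which, after a translation, a unitary map and a dilation, is of the form described in Lemma \ref{piece}. It is closed in $Z$.\smallskip

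\noindent\textsc{Step 1}: \textit{Pieces carry a fixed portion of the mass.} Let $R$ be admissible and of finite mass on an open set $U$. Regularization and Fatou's lemma show that the matrix $R(p)$ has rank at most one for almost every $p$. Almost every $p$ is also a Lebesgue point of the coefficients of $R$ and of all the functions $(2+q\abs R)\log(2+q\abs R)$ with rational $q>0$. Let $p$ be such a point with $R(p)\ne0$. In suitable unitary coordinates, $R(p)=t\,dd^c\abs w^2$ with $t>0$. Let $v$ be a local potential of $R$. Since $3\log3<4$, the function $v(p+sx)/(ts^2)$ satisfies (\ref{hyp}) for all small $s$.

By Lemma \ref{piece}, every sufficiently small ball about $p$ therefore contains a piece which is dominated by $R$ and whose mass is at least $c_1$ times the mass of $R$ in the ball. Here $c_1\in(0,1)$ is an absolute constant. By Vitali's covering theorem, finitely many disjoint balls of this kind carry at least half of the mass of $R$. We subtract the corresponding pieces from $R$ and remove the boundaries of their bidiscs from $U$. The result is an admissible current on an open subset of $U$ of full measure, and its mass is at most $1-c_1/2$ times the mass of $R$.

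Let now $U\subset\subset\Omega$ and $\varepsilon>0$. We start with $R=T$ and repeat this procedure finitely many times. We obtain pieces $S_1,\dots,S_N$ on bidiscs $Z_1,\dots,Z_N$ such that $S:=\sum S_j\le T$ and the mass of $T-S$ in $U$ is less than $\varepsilon$. The current $S$ is closed on $U':=U\setminus\bigcup\partial Z_j$.\smallskip

\noindent\textsc{Step 2}: \textit{The graphs do not cross} (compare [D1]). Let $\nu_j$ be the measure defining $S_j$. In the coordinates of $Z_j$, the function
\[ v_j:=\frac1{2\pi}\int\log\abs{w-h(z)}^2\,d\nu_j(h) \]
is a potential of $S_j$, and it is locally bounded because $S_j\le T$. For all $j$ and $l$ we have on $Z_j\cap Z_l$
\[ 0=S_j\wedge S_l=dd^c(v_jS_l)=\int dd^c\big(v_j|_\Gamma\big)\,d\nu_l(\Gamma). \]
The measure $dd^c(v_j|_\Gamma)$ is the $\nu_j$-integral of the intersection divisors of $\Gamma$ with the graphs of $S_j$. So for $\nu_j\otimes\nu_l$-almost every pair, the two graphs have no isolated intersection point. Isolated intersection points persist under small perturbations of both graphs. Hence the same holds for every pair in $\supp\nu_j\times\supp\nu_l$.

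Let $p\in U'\cap\supp S$. All graphs of the families $\supp\nu_j$ which pass through $p$ coincide near $p$. By compactness of these families, the graphs which pass close to $p$ are close to this germ. Near $p$ they are thus graphs over one common disc, and any two of them are equal or disjoint. So $S$ is uniformly laminar on $U'$, which proves (1).

The same computation, applied to $T\wedge S_l=0$, shows that $u$ is harmonic on $\nu_l$-almost every graph. The graphs in $\supp\nu_l$ lie in $\supp T$. Since $U$ is arbitrary, this proves (2) for $n=2$.\smallskip

\noindent\textsc{Step 3}: \textit{The case $n>2$.} Let $U\subset\subset\Omega$ be a polydisc which meets $\supp T$. After renumbering the coordinates, $u_{1\bar1}$ is positive on a subset of $U$ of positive measure. Consider the restrictions $u_y:=u(\cdot,\cdot,y)$, $y\in\C^{n-2}$, to the slices of $U$. By Fubini's theorem, for almost every $y$ the coefficients of $dd^cu_y$ are the restrictions of those of $T$, and $dd^cu_y$ has finite entropy. Up to a constant factor, the integral over $y$ of the measures $(dd^cu_y)^2$ equals $T^2\wedge(dd^c\norm y^2)^{n-2}=0$. This is clear for smooth functions and follows in general by regularization [BT]. Hence there is a $y$ for which $dd^cu_y$ is admissible and nonzero. Its support lies in $\supp T$, and the case $n=2$ provides the required disc in $U$. \hfill$\Box$\bigskip

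\noindent{\bf Proof of Theorem 2.} Let $u_0:=U_{\varrho_0}(x_n)$, where $\varrho_0\not\equiv0$ is supported in $\{\abs t\le1/2\}$. Let $(\ell_j,r_j)_{j\ge1}$ enumerate all pairs in which $r_j>0$ is rational and $\ell_j=(x_\nu-a)/4$ with $1\le\nu\le n$ and $a\in\D\cap\mathbb Q[i]$. Choose $\varepsilon_j>0$ with $\sum\varepsilon_j<\norm{dd^cu_0}_{L^1(K)}$. We obtain $u_j$ from $u_{j-1}$ by applying Lemma \ref{step} with $\ell_j$, $r_j$, $\varepsilon_j$ and $\alpha=j/(j+1)$.

The functions $u_j$ converge in $C^{1,\alpha}_{\mathrm{loc}}(\D^n)$, for every $\alpha<1$, to a plurisubharmonic function $u$. The forms $dd^cu_j$ converge to $T=dd^cu$ in $L^1(\D^n)$, and $T\ne0$ by the choice of the $\varepsilon_j$. Locally uniform convergence gives $T\wedge T=0$. Fatou's lemma and part (3) of Lemma \ref{step} give $\int\Phi(\abs T)\,d\lambda<\infty$. Moreover,
\[ \supp T\subset\bigcap_jX(u_j)\subset\{\abs{x_n}\le1/2\}. \]

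Suppose that $\supp T$ contains an analytic variety of positive dimension. Then it contains an analytic disc on which some coordinate $x_\nu$ is not constant. This coordinate takes on the disc a value $a\in\mathbb Q[i]$. Restricting to a small disc about a preimage of $a$, we obtain $\gamma\colon\overline\D\to\supp T$ with $x_\nu(\gamma(0))=a$ and $x_\nu\circ\gamma\ne a$ on $\partial\D$. For a suitable $j$ we then have $\ell_j(\gamma(0))=0$ and $\abs{\ell_j\circ\gamma}\ge r_j$ on $\partial\D$. This contradicts part (4) of Lemma \ref{step}. \hfill$\Box$\bigskip

We conclude with three questions which our arguments leave open.\medskip

{\bf Question 1.} For $n>2$, Theorem 1 provides only analytic discs. Is $T$ in this case an integral of pieces of complex hypersurfaces?\medskip

{\bf Question 2.} Let $u$ be a locally bounded plurisubharmonic solution of $(dd^cu)^n=0$ in $\C^n$, $n>2$. Is $(dd^cu)^{n-1}$ laminar if all the currents $(dd^cu)^j$, $1\le j<n$, have coefficients in $L\log L$?\medskip

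{\bf Question 3.} Can the function of Theorem 2 be constructed on the whole of $\C^n$, in such a way that the support of $dd^cu$ is the obstruction to the extension of $CR$ functions in the sense of [HST]?

\end{document}
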